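\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Higher conformal eigenvalues without a gap assumption]{Maximizing higher Laplace eigenvalues in a conformal class without a gap assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the second conformal Laplace eigenvalue is attained on every closed manifold of dimension $n\geq 9$ which is not locally conformally flat, and that this fails in each dimension $3\leq n\leq 8$. For $n\geq 50$, we prove that maximal configurations contain at most $n+1$ bubbles, whatever the index of the eigenvalue, and that on the round sphere the third conformal eigenvalue and infinitely many others are attained.
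\end{abstract}

\maketitle

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 3$, with Laplace eigenvalues $0=\lambda_0<\lambda_1(g)\leq\lambda_2(g)\leq\cdots$. Its conformal eigenvalues
$$\Lambda_k(M,[g])=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)V_{\tilde g}(M)^{\frac2n}$$
are finite \cite{Kor}. We say that $\Lambda_k(M,[g])$ is \emph{attained} if it equals $\lambda_k(fg)V_{fg}(M)^{2/n}$ for a continuous non-zero function $f\geq0$ (see Section \ref{sec1} for the spectrum of $fg$). We set
$$E_k(M)=E_k(M,[g])=\Lambda_k(M,[g])^{\frac n2},\qquad E_0(M)=0 .$$
Unless another metric is specified, $\Sn$ carries the round metric $h$, of volume $\omega_n$. By \cite{EI} and \cite{Pet14,Kim},
\begin{equation}\label{sphere}
E:=E_1(\Sn)=n^{\frac n2}\omega_n,\qquad E_2(\Sn)=2E .
\end{equation}
Colbois and El Soufi \cite{CES} obtained, by attaching spheres to $M$,
\begin{equation}\label{ces}
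E_k(M)\geq E_{k-r}(M)+E_r(\Sn)\qquad\text{for }1\leq r\leq k .
\end{equation}
The main theorem of Petrides \cite{Pet22} asserts that $\Lambda_k(M,[g])$ is attained if these inequalities are strict. Vinokurov \cite{Vin} proved this by another method, within a larger family of problems. We use their results in the following form (\cite[Theorems 0.1 and 0.4]{Pet22}, \cite[Theorems 1.1 and 1.4, Remark 1.5]{Vin}).

\begin{theoA}
Let $k\geq1$.
\begin{enumerate}
\item There are integers $l\geq0$, $k_0\geq0$ and $k_1,\dots,k_l\geq1$ with $k_0+\dots+k_l=k$ and
$$E_k(M)=E_{k_0}(M)+E_{k_1}(\Sn)+\dots+E_{k_l}(\Sn),$$
such that $\Lambda_{k_0}(M,[g])$ (if $k_0\geq1$) and all the $\Lambda_{k_i}(\Sn,[h])$ are attained. Each is attained by a factor $f=|\nabla\Phi|^2$, smooth where it is positive, where $\Phi$ is a $\mathcal C^{1,\gamma}$ $n$-harmonic map into a finite dimensional sphere. The corresponding eigenvalue is $1$, and the coordinates of $\Phi$ are eigenfunctions for it.
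\item For bounded measurable $\alpha,\beta\geq0$ with $\int_M\beta\,dv_g>0$, the $k$-th min-max value $\lambda_k(\alpha,\beta)$ of the quotient $\int\alpha|\nabla\phi|^2dv_g/\int\beta\phi^2dv_g$ satisfies
$$\lambda_k(\alpha,\beta)\int_M\beta\,dv_g\leq\Lambda_k(M,[g])\,\|\alpha\|_{L^{\frac n{n-2}}}.$$
\end{enumerate}
\end{theoA}

We call a decomposition as in (1) a \emph{maximal configuration} with $l$ \emph{bubbles}. For $k=1$, the inequality \eqref{ces} is strict unless $M$ is conformally the round sphere \cite{Pet15}, so $\Lambda_1$ is always attained. For $k\geq2$, strictness remains an assumption in \cite{Pet22,Vin}, and $\Lambda_2(\Sn,[h])$ is not attained \cite{Kim}. Our first result removes the assumption for $k=2$ and weakens it for every $k$.

\begin{theo}\label{theo1}
Assume that $n\geq9$ and that $(M,[g])$ is not locally conformally flat. Then $\Lambda_2(M,[g])$ is attained by a metric $|\nabla\Phi|_g^2\,g$, where $\Phi:M\to\mathbb S^p$ is a $\mathcal C^{1,\gamma}$ $n$-harmonic map whose coordinates are second eigenfunctions. More generally,
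\begin{equation}\label{strict}
E_k(M)>E_{k-1}(M)+E\qquad\text{for every }k\geq1,
\end{equation}
and $\Lambda_k(M,[g])$ is attained as soon as \eqref{ces} is strict for $3\leq r\leq k$.
\end{theo}

The bound on the dimension is optimal.

\begin{theo}\label{theo2}
Let $3\leq n\leq8$. Let $T$ be a smooth symmetric $2$-tensor on $\Sn$ which is not of the form $\mathcal L_Xh+\varphi h$, and let $g_t=h+tT$. For small $t\neq0$, the metric $g_t$ is not locally conformally flat,
$$E_2(\Sn,[g_t])=E_1(\Sn,[g_t])+E,$$
and $\Lambda_2(\Sn,[g_t])$ is not attained.
\end{theo}

Any non-zero trace-free and divergence-free tensor $T$ is admissible.

These two theorems have counterparts for the minimization of the second eigenvalue of the \emph{conformal} Laplacian. There, Ammann and Humbert \cite{AH} proved existence on non locally conformally flat manifolds of positive Yamabe type for $n\geq11$ (see \cite{HPP} for GJMS operators). Premoselli and V\'etois \cite{PV} proved non-existence in a whole neighbourhood of the round metric for $3\leq n\leq10$.

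We borrow from \cite{Aub,AH} the idea of playing the Weyl tensor against the interaction with a bubble. In our problem a bubble of scale $\delta$ gains $\delta^4$ and its interaction costs $\delta^{n/2}$, which explains the threshold. Theorem \ref{theo2} is proved by a perturbation of the folding method of \cite{Nad,GNP,Pet14,Kim}.

\medskip

Our last result concerns all indices $k$ and all conformal classes. It rests on a different mechanism: in large dimension, a suitable cluster of bubbles does better than the disjoint union of its members.

\begin{theo}\label{theo3}
Let $n\geq50$. Then $E_3(\Sn)>3E$, and for all $k_1,\dots,k_{n+2}\geq1$,
$$E_{k_1+\dots+k_{n+2}}(\Sn)>E_{k_1}(\Sn)+\dots+E_{k_{n+2}}(\Sn).$$
\end{theo}

\begin{cor}\label{cor}
Let $n\geq50$.
\begin{enumerate}
\item For every $(M,[g])$ and every $k$, a maximal configuration has at most $n+1$ bubbles.
\item $\Lambda_k(\Sn,[h])$ is attained for $k=3$ and for infinitely many $k$.
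\item $\Lambda_k(\Sn,[h])>n(k\omega_n)^{2/n}$ for every $k\geq3$.
\end{enumerate}
\end{cor}

In Theorem A the number of bubbles is only bounded by $k$. Item (2) contrasts with $\mathbb S^2$, where only the first conformal eigenvalue is attained \cite{KNPP}. The equality $\Lambda_k(\Sn,[h])=n(k\omega_n)^{2/n}$ is stated as a conjecture in \cite{Pet22}. For $n\geq4$ the round metric already contradicts it at $k=n+2$. By (3) and \eqref{sphere}, in large dimension it holds exactly for $k\leq2$.

We do not remove the gap assumption in all cases. For $k\geq3$, Theorem \ref{theo1} does not exclude the non-round bubbles provided by Corollary \ref{cor}, and it says nothing about locally conformally flat classes. We make no claim of optimality for the constant $50$.

\medskip

Section \ref{sec1} reduces lower bounds on $E_k$ to the construction of pairs of densities of small index. Theorems \ref{theo1}, \ref{theo2} and \ref{theo3} are proved in Sections \ref{sec2}, \ref{sec3} and \ref{sec4} respectively. These three sections can be read separately, except that one linear algebra fact from Section \ref{sec2} is reused in Section \ref{sec4}.

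\section{The variational setting}\label{sec1}

\subsection{Generalized metrics}
Let $f\geq0$ be continuous and non-zero. The form $\int|\nabla\phi|^2f^{\frac{n-2}2}dv_g$ on $\mathcal C^\infty(M)$ is closable in $L^2(f^{\frac n2}dv_g)$, because the weights are bounded below on compact subsets of $\{f>0\}$. Its closure has a domain containing the Lipschitz functions, and defines a self-adjoint operator $\Delta_{fg}$ whose min-max values are the $\lambda_k(fg)$. The spectral subspace of $\Delta_{fg}$ for the interval $[0,\lambda_k(fg))$ has dimension at most $k$. We will not need the spectrum to be discrete.

\subsection{Pairs of densities and their index}
Put $\nu=\frac n{n-2}$. For bounded measurable $\alpha,\beta\geq0$, set
$$q_{\alpha,\beta}(\phi)=\int_M\left(\alpha|\nabla\phi|_g^2-\beta\phi^2\right)dv_g,\qquad F(\alpha,\beta)=\frac n2\int_M\beta\,dv_g-\frac{n-2}2\int_M\alpha^\nu dv_g .$$
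Both are unchanged when $(g,\alpha,\beta)$ is replaced by $(w^2g,w^{2-n}\alpha,w^{-n}\beta)$. We say that $(\alpha,\beta)$ has \emph{index at most $k$} if $q_{\alpha,\beta}\geq0$ on a subspace of codimension at most $k$ of the Lipschitz functions. The index is subadditive under addition of pairs.

If $f$ attains $\Lambda_k(M,[g])$ with $\lambda_k(fg)=1$, then $(f^{\frac{n-2}2},f^{\frac n2})$ has index at most $k$, and $F$ takes the value $E_k(M)$ on this pair.

\begin{cl}\label{clF}
If $(\alpha,\beta)$ has index at most $k$, then $F(\alpha,\beta)\leq E_k(M)$.
\end{cl}

\begin{proof}
We may assume $\int\beta>0$. Then $\lambda_k(\alpha,\beta)\geq1$, so Theorem A(2) and Young's inequality give
$$\int\beta\leq\Lambda_k(M,[g])\|\alpha\|_{L^\nu}\leq\frac2nE_k(M)+\frac{n-2}n\int\alpha^\nu .\qedhere$$
\end{proof}

Throughout, $c$ and $C$ are positive constants, independent of the small parameters $\delta$, $t$, $\eps$.

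\section{Exclusion of round bubbles in dimension $n\geq9$}\label{sec2}

\subsection{A bubble at a point where the Weyl tensor is non-zero}
Let $n\geq9$ and let $p\in M$ be a point where the Weyl tensor $W$ does not vanish. By \cite{Cao,Gun} (see also \cite[Section 5]{LP}), we may choose $g$ in its conformal class so that $\det g=1$ in normal coordinates around $p$. Then $\mathrm{Ric}(p)=0$ and
$$g^{-1}x=x,\qquad g^{-1}=I+H+O(|x|^3),\qquad H_{ij}=\tfrac13W_{ikjl}(p)x^kx^l\not\equiv0 .$$
The symmetries of $W$ give $Hx=0$ and $\partial_iH_{ij}=0$.

For small $\delta>0$, let $B=\{|x|<\sqrt\delta\}$ and $U=\frac{2\sqrt n\,\delta}{\delta^2+|x|^2}$. The space $(\R^n,U^2|dx|^2)$ is a round sphere minus a point, with volume $E$ and first eigenvalue $1$. In this subsection, norms and orthogonality refer to this metric. The first eigenspace $V$ is spanned by
$$u_0=\frac{\delta^2-|x|^2}{\delta^2+|x|^2},\qquad u_i=\frac{Ux_i}{\sqrt n}\quad(1\leq i\leq n),\qquad\text{with }\sum_{a=0}^nu_a^2=1 .$$
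We record a fact about $V$.
\begin{itemize}
\item[$(\ast)$] For every symmetric bilinear form $A$ on $V$, there is a linear combination $b$ of the products $u_au_{a'}$ such that $\int b\psi^2U^ndx=A(\psi,\psi)$ on $V$. It satisfies $\|b\|_\infty\leq C\|A\|$ and $\int bU^ndx=\sum_aA(u_a,u_a)$.
\end{itemize}
Indeed, the linear map $b\mapsto A$ is injective between spaces of the same dimension, and the last identity follows from $\sum u_a^2=1$.

From now on we take
$$A(\phi,\phi')=\int_B(g^{ij}-\delta^{ij})\partial_i\phi\,\partial_j\phi'\,U^{n-2}dx .$$

\begin{cl}\label{clweyl}
For small $\delta$ there is a function $b$ with $|b|\leq C\delta^3$ and $\int bU^ndx\geq c\delta^4$, such that every $\phi\in H^1$ with $\int\phi\,U^ndx=0$ satisfies
$$\int_{\R^n}|\nabla\phi|^2U^{n-2}dx+A(\phi,\phi)\geq\int_{\R^n}(1+b)\phi^2U^ndx .$$
\end{cl}

\begin{proof}
Since $|g^{-1}-I|\leq C\delta$ on $B$, we have $|A(\xi,\xi)|\leq C\delta\|\xi\|_{H^1}^2$ for all $\xi$.

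Let $\psi\in V$. As $Hx=0$ and $U$ is radial, $U^{n-2}H\nabla\psi=U^{n-1}Hv$ for a constant vector $v$. This field is divergence-free and tangent to $\partial B$, so $H$ does not contribute to $A(\psi,\xi)$. Since $n>6$, it follows that
\begin{equation}\label{Apsi}
|A(\psi,\xi)|\leq C\Big(\int_{\R^n}|x|^6U^ndx\Big)^{\frac12}\|\psi\|_{L^2}\|\xi\|_{H^1}\leq C\delta^3\|\psi\|_{L^2}\|\xi\|_{H^1}.
\end{equation}

From $\det g=1$ we get $\mathrm{tr}\,g^{-1}-n\geq c|g^{-1}-I|^2$ near $0$. Using $g^{-1}x=x$,
$$\sum_aA(u_a,u_a)=\frac1n\int_B(\mathrm{tr}\,g^{-1}-n)U^ndx\geq\int_{|x|<\delta}(c|H|^2-C|x|^6)U^ndx\geq c\delta^4 .$$
Let $b_0$ be given by $(\ast)$ for the restriction of $A$ to $V$. Then $|b_0|\leq C\delta^3$ by \eqref{Apsi}, and $\int b_0U^ndx\geq c\delta^4$.

Write $\phi=\psi+\xi$ with $\psi\in V$ and $\xi$ orthogonal to $V$ and to the constants. The spectral gap of the sphere above $V$ gives
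\begin{align*}
\int|\nabla\phi|^2U^{n-2}+A(\phi,\phi)-\int(1+b_0)\phi^2U^n&\geq(c-C\delta)\|\xi\|_{H^1}^2-C\delta^3\|\psi\|_{L^2}\|\xi\|_{H^1}\\
&\geq-C\delta^6\|\phi\|_{L^2}^2 .
\end{align*}
It remains to take $b=b_0-C\delta^6$.
\end{proof}

\begin{cl}\label{clindexone}
For a large constant $C_1$, the pair $\alpha_1=(U^{n-2}+C_1)\one_B$, $\beta_1=(1+b)U^n\one_B$ has index at most $1$ on $M$.
\end{cl}

\begin{proof}
Given a Lipschitz function $\phi$ on $M$, define $\tilde\phi$ on $\R^n$ by $\tilde\phi=\phi$ on $B$ and $\tilde\phi(x)=\phi(\delta x/|x|^2)$ outside $B$. The inversion gives
$$\int_{\R^n\setminus B}|\nabla\tilde\phi|^2U^{n-2}dx=\int_B|\nabla\phi|^2\Big(\frac{2\sqrt n}{1+|x|^2}\Big)^{n-2}dx\leq C_1\int_B|\nabla\phi|_g^2\,dv_g .$$
Since $dv_g=dx$ and $1+b>0$, Claim \ref{clweyl} applied to $\tilde\phi$ shows that $q_{\alpha_1,\beta_1}(\phi)\geq0$ whenever $\int\tilde\phi\,U^ndx=0$.
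\end{proof}

\subsection{Proof of Theorem \ref{theo1}}
Assume first that $j=0$ or that $\Lambda_j(M,[g])$ is attained. Then there is a pair $(\alpha_0,\beta_0)$ of index at most $j$ with $F(\alpha_0,\beta_0)=E_j(M)$; for $j=0$ take the zero pair. The pair $(\alpha_0+\alpha_1,\beta_0+\beta_1)$ has index at most $j+1$.

As $\alpha_0$ is bounded and $U\geq\sqrt n$ on $B$, we have $(\alpha_0+\alpha_1)^\nu\leq U^n+CU^2$ on $B$. Moreover
$$\int_BU^2dx+\int_{\R^n\setminus B}U^ndx\leq C\delta^{\frac n2}.$$
Claim \ref{clF} therefore yields
$$E_{j+1}(M)\geq E_j(M)+E+c\delta^4-C\delta^{\frac n2}.$$
Since $n\geq9$, a small $\delta$ gives $E_{j+1}(M)>E_j(M)+E$.

For an arbitrary $j\geq1$, take a maximal configuration $(k_0,\dots,k_l)$ for $E_j(M)$. By \eqref{ces} and the previous case,
$$E_{j+1}(M)\geq E_{k_0+1}(M)+\sum_{i\geq1}E_{k_i}(\Sn)>E_j(M)+E .$$
This proves \eqref{strict}.

Finally, if a maximal configuration for $E_k(M)$ has a bubble with $k_i=r$, then \eqref{ces} is an equality for this $r$. By \eqref{strict} and \eqref{sphere}, this is impossible for $r=1$ and $r=2$. Under the assumption of the theorem, which is empty for $k=2$, we thus have $l=0$, and Theorem A(1) concludes. \qed

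\section{Non-existence near the round sphere in dimension $n\leq8$}\label{sec3}

In this section $3\leq n\leq8$. Replacing $T$ by $-T$ if necessary, we take $t>0$. We define $m_t$ by $E_1(\Sn,[g_t])=(1+m_t)E$. We construct a family of test maps whose $n$-energies are all less than $(2+m_t)E$.

\subsection{Energy of deformed M\"obius maps}
Let $\B$ be the open unit ball of $\R^{n+1}$ and $d\sigma=dv_h/\omega_n$. For $z\in\B$, the M\"obius transformation $M_z$ of $\overline\B$ given on $\Sn$ by
$$M_z(x)=\frac{(1-|z|^2)(x-z)}{|x-z|^2}-z$$
sends $z$ to $0$. Its Jacobian on $\Sn$ is $P_z(x)=\big(\frac{1-|z|^2}{|x-z|^2}\big)^n$. We have $\int P_zd\sigma=1$, and $P_z\,d\sigma$ tends to the Dirac mass at $p$ as $z\to p\in\Sn$.

The distortion of a metric $g$ on $\Sn$ is
$$K(g)=\Big(\frac1n\mathrm{tr}_gh\Big)^{\frac n2}\frac{dv_g}{dv_h}\geq1 .$$
Writing $S^\circ$ for the trace-free part of a small tensor $S$, we have
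\begin{equation}\label{Kexp}
K(h+S)=1+\tfrac14|S^\circ|^2+O(|S|^3).
\end{equation}
If $\Psi:\Sn\to\Sn$ is Lipschitz with $\Psi^*h=\rho^{2/n}h$ almost everywhere, and $\chi$ is a diffeomorphism, then
\begin{equation}\label{energy}
\int|\nabla(\Psi\circ\chi^{-1})|_{g_t}^ndv_{g_t}=E\int K(\chi^*g_t)\rho\,d\sigma .
\end{equation}

For a tangent vector field $X$, put
$$\chi_X(x)=\frac{x+X(x)}{|x+X(x)|},\qquad LX=(\mathcal L_Xh)^\circ,\qquad S(X)=T^\circ+LX,$$
$$J_t(z,X)=\int K(\chi_X^*g_t)P_zd\sigma,\qquad Q(z,X)=\frac14\int|S(X)|^2P_zd\sigma .$$
The function $Q$ is convex in $X$. It extends continuously to $|z|=1$, with value $\frac14|S(X)(z)|^2$. By \eqref{Kexp}, uniformly in $z$ and for $X$ bounded in $\mathcal C^1$,
\begin{equation}\label{Jexp}
J_t(z,tX)=1+t^2Q(z,X)+O(t^3).
\end{equation}

The operator $L^*P_zL$ is elliptic and self-adjoint, and its kernel is the space $\mathfrak c$ of conformal vector fields. So for $z\in\B$, the function $Q(z,\cdot)$ has a unique minimizer $X_z$ in the $L^2(h)$-orthogonal complement $\mathfrak c^\perp$, and $X_z$ is smooth. The assumption on $T$ means that
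$$Q_0:=Q(0,X_0)>0 .$$
From now on we write $\delta=1-|z|$ and $\delta'=1-|z'|$.

\begin{cl}\label{clY}
There are $\delta_0\in(0,\frac14)$ and a continuous map $Y:\overline\B\times\overline\B\to\mathcal C^\infty(T\Sn)$ such that $Y(z,z')=Y(z',z)$, and $Q(z,Y(z,z'))\leq Q_0/8$ whenever $\delta\leq2\delta_0$.
\end{cl}

\begin{proof}
Given $(z,z')$, choose a smooth field $X$ such that $S(X)$ vanishes at those of the points $z,z'$ which lie on $\Sn$. This is a condition on the $1$-jets of $X$ at no more than two points. For all nearby pairs, $Q(\cdot,X)<Q_0/8$ at those points of the pair which lie on $\Sn$.

Glue these fields with a finite partition of unity on $\overline\B\times\overline\B$, and average over the exchange of $z$ and $z'$. By convexity, $Q(z,Y(z,z'))<Q_0/8$ for $|z|=1$. Compactness gives $\delta_0$.
\end{proof}

\begin{cl}\label{clLS}
For small $t$, there are fields $X_{z,t}$, continuous in $z\in\mathcal K:=\{\delta\geq\delta_0\}$, such that $X_{z,t}=tX_z+O(t^2)$ in $\mathcal C^3$ and
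$$J_t(z,X_{z,t})\leq1+m_t\quad\text{for all }z\in\mathcal K .$$
In particular $m_t\geq Q_0t^2-Ct^3$.
\end{cl}

\begin{proof}
The $L^2$-gradient $\mathcal G(z,t,X)\in\mathcal C^{1,1/2}$ of $J_t(z,\cdot)$ depends smoothly on $z$, $t$ and on small $X\in\mathcal C^{3,1/2}$. It vanishes at $(z,0,0)$, where its differential in $X$ is $\frac12L^*P_zL$. The implicit function theorem gives $X_{z,t}\in\mathfrak c^\perp$, smooth in $(z,t)$, such that $\mathcal G(z,t,X_{z,t})\in\mathfrak c$ and $X_{z,t}=tX_z+O(t^2)$, uniformly on $\mathcal K$.

On $\partial\mathcal K$ we have $Q(z,X_z)\leq Q_0/8$ by Claim \ref{clY}. By \eqref{Jexp}, the function $z\mapsto J_t(z,X_{z,t})$ thus reaches its maximum over $\mathcal K$ at an interior point $z$. Let $X=X_{z,t}$. Since $\partial_zX_{z,t}\in\mathfrak c^\perp$, the partial derivative $\partial_zJ_t(z,X)$ vanishes.

Replacing $\chi_X$ by $\chi_X\circ\gamma$, with $\gamma$ a M\"obius transformation, has the same effect on $J_t$ as replacing $z$ by $\gamma(z)$. Hence $\mathcal G(z,t,X)$ is orthogonal to the corresponding variations of $X$. These have the form $Z+O(t\|Z\|)$, with $Z$ ranging over $\mathfrak c$. As $\mathcal G(z,t,X)\in\mathfrak c$, it vanishes for small $t$.

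By \eqref{energy}, the diffeomorphism $u=M_z\circ\chi_X^{-1}$ is then $n$-harmonic from $(\Sn,g_t)$ to $\Sn$. Its $n+1$ coordinates are independent eigenfunctions of $\tilde g=|\nabla u|_{g_t}^2g_t$ with eigenvalue $1$. For small $t$, the metric $\tilde g$ is uniformly close to the round metric $nM_z^*h$, so $\lambda_{n+2}(\tilde g)>1$. Therefore $\lambda_1(\tilde g)=1$, and Claim \ref{clF} gives
$$(1+m_t)E\geq V_{\tilde g}(\Sn)=E\,J_t(z,X).$$
The last assertion follows from \eqref{Jexp} at $z=0$.
\end{proof}

\subsection{A deformation adapted to two bubbles}

\begin{prop}\label{proptwo}
For small $t$, there are diffeomorphisms $\chi_{z,z'}$ of $\Sn$, for $(z,z')\in\B\times\overline\B$, with the following properties.
\begin{enumerate}
\item $\|\chi_{z,z'}-\mathrm{id}\|_{\mathcal C^1}\leq Ct$, and $\chi_{z,z'}$ is continuous in $(z,z')$ for the $\mathcal C^0$ topology.
\item $\chi_{z,z'}=\chi_{z',z}$ if $|z|=|z'|$.
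\item If $|z|\leq|z'|<1$, then $\int K(\chi_{z,z'}^*g_t)\max(P_z,P_{z'})\,d\sigma<2+m_t$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{STEP 1: Construction.} Fix continuous functions $\eta_1,\eta_2,\zeta$ with values in $[0,1]$ such that
\begin{itemize}
\item $\eta_1=0$ on $[0,\delta_0]$ and $\eta_1=1$ on $[2\delta_0,1]$;
\item $\eta_2=0$ on $[0,\delta_0/2]$ and $\eta_2=1$ on $[\delta_0,1]$;
\item $\zeta=1$ on $[0,\delta_0/8]$ and $\zeta=0$ on $[\delta_0/4,1]$.
\end{itemize}
Put $\theta_1=\eta_1(\delta)\zeta(\delta')$, $\theta_2=\eta_2(\delta)\zeta(\delta')$, and
$$X=\theta_1X_{z,t}+(1-\theta_1)\,tY(z,z'),\qquad g'=\chi_X^*g_t .$$
Then $\|g'-h\|_{\mathcal C^2}\leq Ct$.

If $\theta_2=0$ or $\delta'=0$, let $\Theta=\mathrm{id}$. Otherwise, work in normal coordinates $x$ for $h$ centred at $p'=z'/|z'|$, and put $r=|x|$. Let $A=g'(0)^{-1/2}$, let $\Gamma$ denote the Christoffel symbols of $g'$ at $0$, and set
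$$\Theta_0(x)=Ax-\tfrac12\Gamma(Ax,Ax).$$
The polynomial $\Theta_0-\mathrm{id}$ vanishes at $0$ and has coefficients $O(t)$. The tensor $\Theta_0^*g'-h$ is $O(t)$ in $\mathcal C^2$ and has zero $1$-jet at $0$. Hence
\begin{equation}\label{fine}
|\Theta_0^*g'-h|\leq Ct\,r^2\qquad\text{for }r\leq1 .
\end{equation}
With a smooth cut-off $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, define
$$\Theta(x)=x+\theta_2\,\vartheta\big(r/\sqrt{\delta'}\big)\,(\Theta_0(x)-x),$$
extended by the identity. This does not depend on the choice of normal coordinates, and $\|\Theta-\mathrm{id}\|_{\mathcal C^1}\leq Ct$.

We set $\chi_{z,z'}=\chi_X\circ\Theta$. Property (1) is clear. If $\delta=\delta'$, then $\theta_1=\theta_2=0$, which gives (2).

\medskip
\textbf{STEP 2: Proof of (3).} Let $0<\delta'\leq\delta$ and $K=K(\chi_{z,z'}^*g_t)$, so that $0\leq K-1\leq Ct^2$. The integral in (3) is at most $2+I+I'-\mathcal O$, where
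$$I=\int(K-1)P_zd\sigma,\qquad I'=\int(K-1)P_{z'}d\sigma,\qquad\mathcal O=\int\min(P_z,P_{z'})d\sigma .$$
We show that $I+I'-\mathcal O<m_t$.

If $\delta\leq\delta_0/2$, then $\chi_{z,z'}=\chi_{tY}$. Claim \ref{clY} and \eqref{Jexp} give $I+I'\leq\frac14Q_0t^2+Ct^3<m_t$.

Assume now $\delta\geq\delta_0/2$, so that $c\leq P_z\leq C$. Let $D=\{r\leq\sqrt{\delta'}\}$ and $2D=\{r\leq2\sqrt{\delta'}\}$, where $r$ is the distance to $p'$ (an arbitrary point if $z'=0$). On $D$ we have $P_{z'}\geq4^{-n}$, so
\begin{equation}\label{overlap}
\mathcal O\geq c\,\delta'^{\,n/2}.
\end{equation}
If $\delta'\geq\delta_0/8$, it follows that $I+I'-\mathcal O\leq Ct^2-c<0$.

It remains to treat $\delta'\leq\delta_0/8$, where $\zeta(\delta')=1$. We have $P_{z'}\leq C\big(\frac{\delta'}{\delta'^2+r^2}\big)^n$. \emph{Since $n\leq8$}, we also have $r^4\leq r^{n/2}$ on $D$. Therefore
$$\int_{2D}P_zd\sigma+\int_{\Sn\setminus D}P_{z'}d\sigma+\int_Dr^4P_{z'}d\sigma\leq C\delta'^{\,n/2}.$$
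As $\Theta=\mathrm{id}$ outside $2D$, we deduce
\begin{equation}\label{II}
I\leq J_t(z,X)-1+Ct^2\delta'^{\,n/2},\qquad I'\leq\int_D(K-1)P_{z'}d\sigma+Ct^2\delta'^{\,n/2}.
\end{equation}
If $\delta\geq2\delta_0$, then $J_t(z,X)-1\leq m_t$ by Claim \ref{clLS}. If $\delta\leq2\delta_0$, then \eqref{Jexp}, the convexity of $Q$ and Claim \ref{clY} give
\begin{equation}\label{crude}
J_t(z,X)-1\leq\tfrac18Q_0t^2+Ct^3\leq m_t .
\end{equation}
We distinguish two cases.
\begin{itemize}
\item If $\delta\geq\delta_0$, then $\Theta=\Theta_0$ on $D$, so $K-1\leq Ct^2r^4$ there by \eqref{fine}. Hence $I+I'\leq m_t+Ct^2\delta'^{\,n/2}$.
\item If $\delta\leq\delta_0$, then $X=tY$. On $D$,
$$\Theta^*g'-h=(1-\theta_2)(g'-h)+\theta_2(\Theta_0^*g'-h)+O(t^2),$$
so that $K-1\leq\frac12t^2|S(Y)|^2+Ct^2r^4+Ct^3$. By Claim \ref{clY} at $z'$, \eqref{II} and \eqref{crude},
$$I+I'\leq\tfrac38Q_0t^2+Ct^3+Ct^2\delta'^{\,n/2}\leq m_t+Ct^2\delta'^{\,n/2}.$$
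\end{itemize}
In both cases \eqref{overlap} gives $I+I'-\mathcal O<m_t$ for small $t$, uniformly in $(z,z')$.
\end{proof}

\subsection{A topological lemma}
For $b\in\Sn$, let $R_b$ be the linear reflection in $b^\perp$. The following is a variant of degree lemmas of \cite{Pet14,KS}.

\begin{cl}\label{cltop}
Let $\mathcal W:\overline\B\times\overline\B\to\R^{n+1}\times\R^{n+1}$ be continuous. Assume that $\mathcal W(z,b)=(-z,0)$ for $|z|=1$, and that $\mathcal W(R_bz,-b)=(R_b\times R_b)\mathcal W(z,b)$ for $|b|=1$. Then $\mathcal W$ has a zero.
\end{cl}

\begin{proof}
Identifying $(z,b)$ with $(R_bz,-b)$ for $|b|=1$ produces a compact manifold $N$ of dimension $2n+2$, with boundary $\{|z|=1\}$. The maps $R_b\times R_b$ glue the trivial bundle into a vector bundle of rank $2n+2$ over $N$.

Both $\mathcal W$ and $\mathcal W_0(z,b)=(-z,(1-|z|)b)$ are sections of this bundle. They agree and do not vanish on $\partial N$, so they have the same relative Euler class in $H^{2n+2}(N,\partial N;\mathbb Z/2)$. The only zero of $\mathcal W_0$ is $(0,0)$, near which $\mathcal W_0$ is a homeomorphism. The class is therefore non-zero.
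\end{proof}

\subsection{Proof of Theorem \ref{theo2}}
For $p\in\Sn$ and $0\leq s<1$, consider the cap $C_{p,s}=\{x\cdot p\leq s\}$. Let $R_{p,s}$ be the M\"obius reflection of $\overline\B$ which fixes $\partial C_{p,s}$ pointwise. The folding map $F_{p,s}:\Sn\to C_{p,s}$ is the identity on $C_{p,s}$ and $R_{p,s}$ elsewhere. For $z\in\B$, define
$$\Psi_{z,p,s}=M_z\circ F_{p,s}\circ\chi_{z,z'}^{-1},\qquad z'=R_{p,s}(z).$$
As $s\to1$, we have $z'\to p$, and $F_{p,s}\to\mathrm{id}$ away from $p$. By construction $\chi_{z,p}=\chi_X$ for a field $X=X(z,p)$. We continue the family for $1\leq s\leq2$ by
$$\Psi_{z,p,s}=M_z\circ\chi_{(2-s)X(z,p)}^{-1}.$$

\medskip
\textbf{STEP 1:} Each map of the family satisfies
\begin{equation}\label{bound}
\int|\nabla\Psi_{z,p,s}|_{g_t}^ndv_{g_t}<(2+m_t)E .
\end{equation}

For $s<1$, we apply \eqref{energy} with $\rho=P_z$ on $C_{p,s}$ and $\rho=P_{z'}$ elsewhere. The hyperbolic half-space bounded at infinity by $C_{p,s}$ contains $0$. If it also contains $z$, then $|z|\leq|z'|$ and $\rho=\max(P_z,P_{z'})$, so Proposition \ref{proptwo} applies. Otherwise $\rho=\min(P_z,P_{z'})$. In that case, and also for $s\geq1$, we have $\int\rho\,d\sigma\leq1$, and the energy is at most $(1+Ct^2)E<2E$.

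\medskip
\textbf{STEP 2:} Choice of a balanced map.

Let $f\geq0$ be continuous with $\lambda_2:=\lambda_2(fg_t)>0$, and let $d\mu=f^{n/2}dv_{g_t}$. The spectral subspace for $[0,\lambda_2)$ is spanned by the constants and by one function $\phi_1\in L^2(\mu)$ of mean zero, possibly $\phi_1=0$. Since $\Psi_{z,p,2}$ does not depend on $p$, we may set
$$\mathcal W(z,b)=\frac1{\mu(\Sn)}\Big(\int\Psi_{z,p,s}\,d\mu,\ \int\Psi_{z,p,s}\,\phi_1d\mu\Big),\qquad b=\Big(1-\frac s2\Big)p .$$
By dominated convergence, $\mathcal W$ is continuous on $\B\times\overline\B$.

We have $|M_z(x)+z|=(1-|z|^2)/|x-z|$. Moreover $R_{p,s}$ is $1$-Lipschitz on $C_{p,s}$, and the deformations $\chi$ are uniformly bi-Lipschitz. So the preimage of a Euclidean ball of radius $r$ by $F_{p,s}\circ\chi^{-1}$ lies in two balls of radius $Cr$. It follows that $\Psi_{z,p,s}+z\to0$ in $\mu$-measure as $|z|\to1$, uniformly in $(p,s)$. Hence $\mathcal W$ extends continuously by $(-z,0)$ on $|z|=1$.

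At $s=0$ we have $z'=R_pz$, $F_{-p,0}=R_pF_{p,0}$ and $M_{R_pz}R_p=R_pM_z$. Together with Proposition \ref{proptwo}(2), this gives $\Psi_{R_pz,-p,0}=R_p\Psi_{z,p,0}$. Claim \ref{cltop} now provides a map $\Psi$ in the family whose coordinates are orthogonal to $1$ and $\phi_1$.

\medskip
\textbf{STEP 3:} Conclusion.

Since $|\Psi|=1$, H\"older's inequality gives
$$\lambda_2\,\mu(\Sn)\leq\int|\nabla\Psi|_{g_t}^2f^{\frac{n-2}2}dv_{g_t}\leq\Big(\int|\nabla\Psi|_{g_t}^ndv_{g_t}\Big)^{\frac2n}\mu(\Sn)^{\frac{n-2}n}.$$
By \eqref{bound}, $\lambda_2^{n/2}\mu(\Sn)<E_1(\Sn,[g_t])+E$ for every $f$. With \eqref{ces}, this proves the equality in the theorem and shows that the supremum is not attained.

If $g_t$ were locally conformally flat, it would be conformally equivalent to $h$ by Kuiper's theorem \cite{Kui}. This contradicts $m_t>0$. \qed

\section{Clusters of bubbles in dimension $n\geq50$}\label{sec4}

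We superpose $m$ bubbles placed at the vertices of a regular simplex, with $m=3$ or $m=n+2$. The gradients of their eigenfunctions cannot match across all the interfaces at once. This forces a gain which, for large $n$, exceeds the cost of the superposition. In this section $v_n$ is the volume of the unit ball of $\R^n$, and $B_r$ is the ball of radius $r$ centred at $0$.

\subsection{The configuration}
Let $p_1,\dots,p_m\in\Sn$ have all their mutual Euclidean distances equal to $d$, and put $e_{ij}=(p_i-p_j)/d$. The reflection $R_{ij}$ in $e_{ij}^\perp$ exchanges $p_i$ and $p_j$ and fixes the other points. Consider the stereographic projections
$$\tau_i(x)=d\,\frac{x-p_i}{|x-p_i|^2}+\frac d2p_i\ \in H_i:=p_i^\perp\cong\R^n,$$
whose conformal factors are $|\tau_i'|=d/|x-p_i|^2$. For distinct $i,j,l$ they satisfy
\begin{equation}\label{tau}
|\tau_i(x)-\tau_i(p_j)|=\frac{|x-p_j|}{|x-p_i|},\qquad\tau_i(p_j)-\tau_i(p_l)=e_{jl},\qquad\tau_jR_{ij}=R_{ij}\tau_i .
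\end{equation}
Let $B_{ij}\subset H_i$ be the unit ball centred at $\tau_i(p_j)$. Then $R_{ij}B_{ij}=B_{ji}$. The equator $\Sn\cap e_{ij}^\perp$ is mapped by $\tau_i$ onto $\partial B_{ij}$, and $\tau_j=R_{ij}\tau_i$ on it.

For fixed $i\neq j$, the $m-2$ unit vectors $e_{jl}$, $l\neq i,j$, have mutual scalar products $\frac12$. The largest eigenvalue of their Gram matrix is $\frac{m-1}2$, so
\begin{equation}\label{gram}
\sum_{l\neq i,j}(v\cdot e_{jl})^2\leq\frac{m-1}2|v|^2\qquad\text{for all }v .
\end{equation}

\begin{cl}\label{clfrus}
For $a_i\in H_i$, let $\mathcal M(a)=\sum_{i<j}|a_i-R_{ij}a_j|^2$. Then
\begin{align*}
\mathcal M(a)&\geq(a_1\cdot e_{23})^2+(a_2\cdot e_{31})^2+(a_3\cdot e_{12})^2&&\text{if }m=3,\\
\mathcal M(a)&\geq|a_1|^2+\dots+|a_m|^2&&\text{if }m=n+2 .
\end{align*}
\end{cl}

\begin{proof}
For distinct $i,j,l$, put $x_i=a_i\cdot e_{jl}$, $x_j=a_j\cdot e_{li}$ and $x_l=a_l\cdot e_{ij}$. Since $R_{ij}e_{jl}=-e_{li}$, we have $(a_i-R_{ij}a_j)\cdot e_{jl}=x_i+x_j$, and similarly after cyclic permutations. Moreover
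$$(x_i+x_j)^2+(x_j+x_l)^2+(x_l+x_i)^2\geq x_i^2+x_j^2+x_l^2 .$$
Summing over all triples and using \eqref{gram}, we get
$$\frac{m-1}2\mathcal M(a)\geq\sum_i\ \sum_{j<l,\ j,l\neq i}(a_i\cdot e_{jl})^2 .$$
For $m=3$ this is the claim. For $m=n+2$, the inner sum runs over the edges of a regular simplex of $H_i$ with unit sides, and it equals $\frac{n+1}2|a_i|^2$.
\end{proof}

Set
$$\Gamma=1+\frac32\Big(\frac34\Big)^{\frac n2}\Big(m-2+\frac{n(m-1)}2\Big).$$
In both cases $m=3$ and $m=n+2$, this quantity decreases with $n$ for $n\geq50$. As $(3/4)^{25}<8\cdot10^{-4}$, we obtain for $n\geq50$
\begin{equation}\label{Gamma}
\Gamma<\tfrac32\quad\text{if }m=3,\qquad\Gamma<3\quad\text{if }m=n+2 .
\end{equation}

\begin{cl}\label{cldip}
For every $\kappa_1<nv_n/\Gamma$ there is a ball $B_L\subset H_i$, containing all the $B_{ij}$, such that
$$\kappa_1\sum_{j\neq i}\Big|\fint_{B_{ij}}\nabla\xi\Big|^2\leq\int_{B_L}|\nabla\xi|^2\qquad\text{for all }\xi\in H^1(B_L).$$
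\end{cl}

\begin{proof}
By weak compactness, it is enough to prove the inequality with $\kappa_1=nv_n/\Gamma$ and $L=\infty$, for $\xi\in H^1_{loc}$ with $\nabla\xi\in L^2$.

Let $\Pi$ be the orthogonal projection of $L^2(\R^n,\R^n)$ onto curl-free fields. Write $\one_{B_1}*\one_{B_1}(y)=v_n\gamma(|y|)$, and let $N$ be the radial solution of $\sum_a\partial_a^2N=v_n\gamma(|y|)$ which decays at infinity. For constant vectors $w,w'$,
$$\int\Pi(\one_{B_1}w)\cdot\one_{B_1+y}\,w'=\nabla^2N(y)(w,w').$$
The radial equation gives $\nabla^2N(0)=\frac{v_n}nI$ and, for $|y|=1$,
$$\nabla^2N(y)=\frac{v_n}n\Big(\theta I-n\big(\theta-\gamma(1)\big)\,y\otimes y\Big),\qquad\theta=n\int_0^1\gamma(r)r^{n-1}dr .$$
Here $0\leq\gamma(1)\leq\theta$, since $\gamma$ is non-increasing.

The intersection of two unit balls whose centres are at distance $r$ lies in a ball of radius $\sqrt{1-r^2/4}$, so $\gamma(r)\leq(1-r^2/4)^{n/2}$. The substitution $\varrho=r\sqrt{1-r^2/4}$ then gives
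$$\theta\leq\int_0^{\sqrt3/2}\frac{1-r^2/4}{1-r^2/2}\,n\varrho^{n-1}d\varrho\leq\frac32\Big(\frac34\Big)^{\frac n2}.$$
With \eqref{tau} and \eqref{gram}, we obtain for all vectors $w_j\in H_i$
\begin{align*}
\Big\|\Pi\sum_j\one_{B_{ij}}w_j\Big\|^2&\leq\frac{v_n}n\Big(\sum_j|w_j|^2+\theta\sum_{j\neq l}\big(|w_j||w_l|+n|w_j\cdot e_{jl}||w_l\cdot e_{jl}|\big)\Big)\\
&\leq\frac{v_n\Gamma}n\sum_j|w_j|^2 .
\end{align*}
Take $w_j=\fint_{B_{ij}}\nabla\xi$. Then $v_n\sum|w_j|^2=\int\nabla\xi\cdot\Pi\sum\one_{B_{ij}}w_j$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Proof of Theorem \ref{theo3}}
If $m=3$, let $k_1=k_2=k_3=1$. If $m=n+2$, Theorem A(1) and \eqref{ces} reduce the proof to the case where each $\Lambda_{k_i}(\Sn,[h])$ is attained as in that theorem. Let $k=\sum k_i$.

For each $i$, choose a maximal metric with $\lambda_{k_i}=1$, round if $m=3$. Take a stereographic chart centred at a point where this metric is non-degenerate. After a dilation, the metric reads $w_i^2|dx|^2$ on $H_i$, where $w_i$ is bounded, continuous, smooth near $0$, and $w_i(0)=1$. Put
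$$\|\phi\|_i^2=\int\phi^2w_i^ndx,\qquad D_i(\phi)=\int|\nabla\phi|^2w_i^{n-2}dx,\qquad q_i(\phi)=D_i(\phi)-\|\phi\|_i^2 .$$

Let $\eps>0$ be small. A Lipschitz function $\phi$ on $\Sn$ defines functions $\phi_i$ on $H_i$ by $\phi_i(\eps\tau_i(x))=\phi(x)$. Let $\mathcal V$ be the space of those $\phi$ for which each $\phi_i$ is orthogonal to the spectral subspace of $w_i^2|dx|^2$ for $[0,1)$. Its codimension is at most $k$.

Fix $0<\kappa'<\kappa<\frac{nv_n}{2\Gamma}$. Then fix $\kappa_1\in(2\kappa,nv_n/\Gamma)$ and $\eta>0$ such that $2\kappa(1+\eta)^2\leq(1-2\eta)\kappa_1$. For $\phi\in\mathcal V$, write $\phi_i=\psi_i+\xi_i$, where $\psi_i$ and $\xi_i$ are the spectral projections on $[1,1/\eta]$ and $(1/\eta,\infty)$. Then
\begin{equation}\label{split}
q_i(\phi_i)\geq q_i(\psi_i)+(1-\eta)D_i(\xi_i),\qquad q_i(\psi_i)\geq0 .
\end{equation}
Every power of the Laplacian is bounded on the spectral subspace for $[1,1/\eta]$. By interior elliptic estimates, there is $r_0>0$ such that every $\psi$ in this subspace satisfies
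\begin{equation}\label{C2}
\|\psi\|_{\mathcal C^2(B_{r_0})}\leq C\|\psi\|_i .
\end{equation}
We set $a_i=\nabla\psi_i(0)\in H_i$.

\medskip
\textbf{STEP 1:} For small $\eps$ and all $\phi\in\mathcal V$,
\begin{equation}\label{gain}
\sum_iq_i(\phi_i)\geq\kappa\eps^n\mathcal M(a)+\sum_i\Big(q_i(\psi_i)+\eta D_i(\xi_i)-C\eps^{n+2}\|\phi_i\|_i^2\Big).
\end{equation}

On $\eps\,\partial B_{ij}$ we have $\phi_i=\phi_j\circ R_{ij}$. The divergence theorem therefore gives
$$\fint_{\eps B_{ij}}\nabla\phi_i=R_{ij}\fint_{\eps B_{ji}}\nabla\phi_j .$$
Let $y_{ij}=\fint_{\eps B_{ij}}\nabla\xi_i$. By \eqref{C2},
$$|a_i-R_{ij}a_j|\leq|y_{ij}|+|y_{ji}|+C\eps\big(\|\phi_i\|_i+\|\phi_j\|_j\big),$$
and hence
$$\mathcal M(a)\leq2(1+\eta)\sum_{i\neq j}|y_{ij}|^2+C\eps^2\sum_i\|\phi_i\|_i^2 .$$
Since $w_i\to1$ uniformly on $B_{\eps L}$, the rescaled Claim \ref{cldip} gives $\kappa_1\eps^n\sum_j|y_{ij}|^2\leq(1+\eta)D_i(\xi_i)$. Our choice of $\eta$ and \eqref{split} yield \eqref{gain}.

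\medskip
\textbf{STEP 2:} There are pairs $(\alpha_i,\beta_i)$ on $H_i$, with $\alpha_i\leq w_i^{n-2}$, such that for small $\eps$ we have $\sum_iq_{\alpha_i,\beta_i}(\phi_i)\geq0$ on $\mathcal V$ and
\begin{equation}\label{Fgain}
\sum_iF(\alpha_i,\beta_i)\geq\sum_iE_{k_i}(\Sn)+8\binom m2v_n\eps^n .
\end{equation}

\emph{Case $m=n+2$.} Take
$$\alpha_i=w_i^{n-2}-\kappa'\eps^n\frac{\one_{B_{\sqrt\eps}}}{|B_{\sqrt\eps}|},\qquad\beta_i=\big(1-\eps^{n+\frac12}\big)w_i^n .$$
These are non-negative for small $\eps$. By \eqref{C2},
$$\kappa'\eps^n\fint_{B_{\sqrt\eps}}|\nabla\phi_i|^2\leq\kappa\eps^n|a_i|^2+C\eps^{n+1}\|\phi_i\|_i^2+C\eps^{\frac n2}D_i(\xi_i).$$
So \eqref{gain} and Claim \ref{clfrus} give the positivity on $\mathcal V$.

Moreover $F(\alpha_i,\beta_i)=E_{k_i}(\Sn)+\frac n2\kappa'\eps^n+o(\eps^n)$. The total gain, divided by $\binom m2\eps^n$, tends to $\frac n{n+1}\kappa'$. By \eqref{Gamma}, $\frac{n^2}{2(n+1)\Gamma}>8$, so \eqref{Fgain} holds if $\kappa'$ is close enough to $\frac{nv_n}{2\Gamma}$.

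\emph{Case $m=3$.} Let $e_1,e_2,e_3$ stand for $e_{23},e_{31},e_{12}$, and let $V_i$ be the first eigenspace of the round metric $w_i^2|dx|^2$. By $(\ast)$ there is a bounded function $b_i$, independent of $\eps$, with
$$\int b_i\psi^2w_i^ndx=(\nabla\psi(0)\cdot e_i)^2\quad\text{on }V_i,\qquad\int b_iw_i^ndx=\sum_a(\nabla u_a(0)\cdot e_i)^2=\frac1n .$$
The last equality holds because $(u_0,\dots,u_n)$ pulls the metric of the unit sphere back to $\frac1nw_i^2|dx|^2$. Take
$$\alpha_i=w_i^{n-2},\qquad\beta_i=\big(1+\kappa'\eps^nb_i-\eps^{n+\frac12}\big)w_i^n .$$
Let $\phi_i^\perp$ be the component of $\phi_i$ orthogonal to $V_i$. By \eqref{C2} and the spectral gap above $V_i$,
$$\int b_i\phi_i^2w_i^ndx\leq(a_i\cdot e_i)^2+C\|\phi_i\|_i\|\phi_i^\perp\|_i,\qquad\|\phi_i^\perp\|_i^2\leq C\big(q_i(\psi_i)+\eta D_i(\xi_i)\big).$$
Consequently
$$\kappa'\eps^n\int b_i\phi_i^2w_i^ndx\leq\kappa\eps^n(a_i\cdot e_i)^2+q_i(\psi_i)+\eta D_i(\xi_i)+C\eps^{2n}\|\phi_i\|_i^2 .$$
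Again \eqref{gain} and Claim \ref{clfrus} give the positivity on $\mathcal V$.

Here $F(\alpha_i,\beta_i)=E+\frac12\kappa'\eps^n+o(\eps^n)$ and $\binom m2=m$. By \eqref{Gamma}, $\frac n{4\Gamma}>8$, so \eqref{Fgain} holds if $\kappa'$ is close enough to $\frac{nv_n}{2\Gamma}$.

\medskip
\textbf{STEP 3:} The cost of the superposition.

On $(\Sn,h)$, define
$$\hat\alpha_i=(\eps|\tau_i'|)^{n-2}\,\alpha_i(\eps\tau_i),\qquad\hat\beta_i=(\eps|\tau_i'|)^n\,\beta_i(\eps\tau_i).$$
For each $\eps$ these functions are bounded, since $\eps\tau_i$ followed by the inverse of the $i$-th chart is a M\"obius transformation. By conformal invariance and Step 2, the pair $(\sum\hat\alpha_i,\sum\hat\beta_i)$ has index at most $k$.

Let $G(x,y)=(x+y)^\nu-x^\nu-y^\nu$ for $x,y\geq0$. Since $1<\nu\leq2$, this function is non-decreasing and concave in each variable, and it vanishes when one of them does. It is thus subadditive in each variable, and an induction gives
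$$\Big(\sum_ix_i\Big)^\nu\leq\sum_ix_i^\nu+\sum_{i<j}G(x_i,x_j).$$
By Claim \ref{clF},
\begin{equation}\label{total}
E_k(\Sn)\geq\sum_iF(\alpha_i,\beta_i)-\frac{n-2}2\sum_{i<j}\int_{\Sn}G(\hat\alpha_i,\hat\alpha_j)\,dv_h .
\end{equation}

The function $G$ is homogeneous of degree $\nu$, and $\alpha_i\leq w_i^{n-2}$ with $w_i$ bounded. Dominated convergence, \eqref{tau} and the symmetry under inversion give
\begin{align*}
\limsup_{\eps\to0}\eps^{-n}\int_{\Sn}G(\hat\alpha_i,\hat\alpha_j)\,dv_h&\leq\int_{\Sn}G\big(|\tau_i'|^{n-2},|\tau_j'|^{n-2}\big)dv_h\\
&=\int_{\R^n}G(1,|x|^{4-2n})\,dx=2nv_n\int_1^\infty G(1,r^{4-2n})r^{n-1}dr .
\end{align*}
Since $G(1,y)\leq\nu y+\frac{\nu(\nu-1)}2y^2-y^\nu$, the last integral is at most
$$\frac n{(n-2)(n-4)}+\frac n{(n-2)^2(3n-8)}-\frac1n .$$
Its finiteness justifies the use of dominated convergence. Each pair $i<j$ therefore costs, in \eqref{total}, at most
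$$\Big(\frac{6n-8}{n-4}+\frac{n^2}{(n-2)(3n-8)}+o(1)\Big)v_n\eps^n .$$
For $n\geq50$ and small $\eps$, this is less than $7v_n\eps^n$. Together with \eqref{Fgain}, we obtain
$$E_k(\Sn)\geq\sum_iE_{k_i}(\Sn)+\binom m2v_n\eps^n,$$
which proves Theorem \ref{theo3}. \qed

\subsection{Proof of Corollary \ref{cor}}
Suppose that a maximal configuration for $E_k(M)$ has at least $n+2$ bubbles. Grouping $n+2$ of them and applying Theorem \ref{theo3} and \eqref{ces} gives $E_k(M)>E_k(M)$, which is absurd. This proves (1).

When $M=\Sn$, it follows that every $k$ is a sum of at most $n+2$ indices at which the supremum is attained. There are thus infinitely many such indices. If a maximal configuration for $E_3(\Sn)$ had several components, \eqref{sphere} would give $E_3(\Sn)=3E$, contrary to Theorem \ref{theo3}. It therefore has a single component, and $\Lambda_3(\Sn,[h])$ is attained. This proves (2).

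Finally, \eqref{ces} gives $E_k(\Sn)\geq E_3(\Sn)+(k-3)E>kE$ for $k\geq3$, which is (3). \qed

\end{document}
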